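\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.25cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\Gin}{\operatorname{Gin}_\infty}
\newcommand{\dto}{\overset{\mathrm d}{\to}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\bG}{\mathbf G}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Determinant Fields and the Clock-to-Ginibre Transition for Noisy Toeplitz Matrices}
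\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the microscopic eigenvalue statistics of an $N\times N$ banded Toeplitz matrix perturbed by i.i.d.\ noise of size $N^{-\gamma}$, $\gamma>1/2$, near the simple points of its symbol curve. There is a transition at $\gamma=1$. At this value the normalized characteristic polynomial converges to a random entire function built from a Volterra operator and a Gaussian array. For $\gamma>1$ the eigenvalues locally form a randomly shifted arithmetic progression. These two results need only two moments. For $\gamma<1$ the eigenvalues fill a band of width of order $N^{1-2\gamma}$, and inside the band they converge to the infinite Ginibre process, under additional moment assumptions. The corresponding eigenvectors are delocalized, and for Gaussian noise they equidistribute. This treats the range of exponents left open by the localization theorem of Basak, Vogel, and Zeitouni.
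\end{abstract}

\section{Preliminaries}

\subsection{Noisy Toeplitz matrices and assumptions}

Let $a(\zeta)=\sum_{|l|\le q}a_l\zeta^l$ be a Laurent polynomial and $T_N(a)=(a_{k-j})_{j,k=1}^N$. We consider
\[
M_N:=T_N(a)+\delta X_N,\qquad \delta=\delta_N>0,
\]
where the entries of $X=X_N$ are independent copies of a fixed complex random variable $\xi$ with $\E\xi=0$ and $\E|\xi|^2=1$. When $\delta=N^{-\gamma}$ with $\gamma>1/2$, most eigenvalues are known to approach the curve $a(\T)$, where $\T$ is the unit circle. We ask how they are arranged at the scale of their spacing. Earlier work is discussed in Remarks~\ref{rem:earlier} and~\ref{rem:methods}.

A point $\zeta_0\in\T$ is \emph{simple} if
\[
\alpha=\alpha(\zeta_0):=\zeta_0a'(\zeta_0)\neq0
\]
and $a(\zeta)\ne a(\zeta_0)$ for every other $\zeta\in\T$. The simple points form an open set. Let $d$ be the winding number of $(a(\zeta)-a(\zeta_0))/(\zeta-\zeta_0)$ on $\T$. Reversing the order of the basis replaces $a(\zeta)$ by $a(1/\zeta)$ and $d$ by $-d-1$, and preserves the law of $X$. We therefore assume $d\ge0$ in Sections~\ref{sec:critical} and~\ref{sec:clock}. For the Jordan block $a(\zeta)=\zeta$, every point is simple and $d=0$.

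For $\lambda$ near $\zeta_0$ write
\begin{equation}\label{eq:factor}
a(\zeta)-a(\lambda)=\zeta^d(\zeta-\lambda)\,b(\zeta),\qquad b=b_+b_-,\qquad \frac1{b_-(\zeta)}=\sum_{k\ge0}h_k\zeta^{-k},\quad h_0=1 .
\end{equation}
The Laurent polynomial $b$ has no zeros on $\T$ and has winding number zero. Its Wiener--Hopf factors $b_+$ and $b_-$ are holomorphic and zero-free on $|\zeta|\le1$ and on $1\le|\zeta|\le\infty$, respectively. These objects depend continuously on $\lambda$, and $|h_k|\le Ce^{-ck}$. We set $h_k=0$ for $k<0$. At $\lambda=\zeta_0$ we have $\zeta_0^{d+1}b(\zeta_0)=\alpha$.

\begin{assumption}[used for $\gamma\ge1$]\label{ass:weak}
Either $\E\xi^2=0$ or $\zeta_0\neq\pm1$. If $d\ge1$, the law of $\xi$ has no atoms.
\end{assumption}

\begin{assumption}[used for $\gamma<1$]\label{ass:strong}
All moments of $\xi$ are finite and $\E\xi^2=0$. If $\gamma\le2/3$, also $\E\xi^3=\E\xi^2\bar\xi=0$.
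\end{assumption}

Assumption~\ref{ass:weak} allows real Bernoulli noise when $d=0$ and $\zeta_0\ne\pm1$. Assumption~\ref{ass:strong} allows, for example, the uniform law on $\{\pm1,\pm i\}$.

\subsection{Notation}

We write $\|\cdot\|$ for the operator norm, $\|\cdot\|_2$ for the Hilbert--Schmidt norm, and $J_N$ for the matrix that reverses $N$ coordinates. Traces are not normalized. A Ginibre matrix has independent standard complex Gaussian entries.

Point processes carry the vague topology, and holomorphic functions the topology of locally uniform convergence. The zeros of $f$, with multiplicity, form the point process $\mathcal Z(f)$. By Hurwitz's theorem, $\mathcal Z$ is continuous at every $f\not\equiv0$. We put
\[
\mathcal Z_N(z,s):=\big(\spec(M_N)-z\big)/s .
\]
The process $\Gin$ is determinantal with kernel $\pi^{-1}\exp(z\bar w-|z|^2/2-|w|^2/2)$.

An event has \emph{overwhelming probability} if it fails with probability $O(N^{-D})$ for every $D$. We write $U\prec V$ if, for every $\epsilon>0$, the bound $|U|\le N^\epsilon V$ has overwhelming probability, uniformly in the parameters.

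For a square matrix $Y$ and $\eps>0$, set
\begin{equation}\label{eq:herm}
\bG(\eps):=\begin{pmatrix}-i\eps&Y\\Y^*&-i\eps\end{pmatrix}^{-1}
=\begin{pmatrix}i\eps\widetilde H&YH\\HY^*&i\eps H\end{pmatrix},
\end{equation}
where $H=H_u=(Y^*Y+u)^{-1}$, $\widetilde H=\widetilde H_u=(YY^*+u)^{-1}$ and $u=\eps^2$. We use repeatedly that $\|\bG\|\le1/\eps$, that $\bG^*\bG=\bG\bG^*=\Im\bG/\eps$, that $\eps\Im\bG(\eps)$ increases with $\eps$, and that $\Im\bG(\eps)/\eps$ decreases.

\section{Main results}

\subsection{The critical determinant field}\label{sec:critical}

Fix a simple point $\zeta_0$. Let $W$ be an $\infty\times d$ matrix whose columns are an orthonormal basis for the span of the sequences $(h_{k-i})_{k\ge1}$, $1\le i\le d$, taken at $\lambda=\zeta_0$. With $X_\infty$ an infinite array of independent copies of $\xi$, define the $d\times d$ matrix
\[
\Xi:=W^\top X_\infty W .
\]
Let $\mathcal G$ be an infinite array with upper left block $\Xi$, whose other entries are independent standard complex Gaussians, independent of $\Xi$. Let $\mathcal G_m$ be its leading $m\times m$ block. For a $K\times K$ matrix $A$, put
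\begin{equation}\label{eq:calD}
\mathcal D(A):=\det\big(\diag(0_d,I_K)+\mathcal G_{d+K}\diag(I_d,A)\big).
\end{equation}
When $d=0$ this is $\det(I+\mathcal G_KA)$ with $\mathcal G_K$ Ginibre, and we set $\det\Xi=1$.

On $L^2[0,1]$ consider the Volterra operator
\[
(\mathcal V_wf)(x):=\int_x^1e^{w(x-y)}f(y)\,dy,\qquad w\in\C .
\]
Let $\mathcal V_w^{[K]}$ be its leading $K\times K$ block in the basis $\varphi_m(x)=\sqrt2\sin(\pi mx)$. For $\beta>0$ define
\[
Q^{[K]}_\beta(w):=\mathcal D\big(\beta\mathcal V_w^{[K]}\big).
\]

\begin{theorem}[Critical determinant field]\label{thm:critical}
Let Assumption~\ref{ass:weak} hold. As $K\to\infty$, $Q_\beta^{[K]}$ converges in probability to a random entire function $Q_\beta$, which almost surely is not identically zero. If $N\delta\to\beta|\alpha|$, there are deterministic zero-free holomorphic functions $c_N$, defined on discs exhausting $\C$, such that
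\[
\frac{\det\big(M_N-a(\zeta_0e^{w/N})\big)}{c_N(w)}\dto Q_\beta(w)
\]
locally uniformly in $w$. Consequently,
\[
\mathcal Z_N\big(a(\zeta_0),\alpha/N\big)\dto\mathcal Z(Q_\beta).
\]
When $d=0$, the limit depends on the symbol and the noise only through $\beta$.
\end{theorem}

\begin{proof}
\emph{A dimension-free estimate.} For a deterministic $N\times N$ matrix $R$, let
\[
D(R):=\det(I+XR)=\sum_{|I|=|J|}\det X_{I,J}\,\det R_{J,I}.
\]
Products of entries of $X$ over distinct sets of positions are orthonormal. Hence the minors of $X$ are orthogonal, and a minor of order $k$ has second moment $k!$. By the Cauchy--Binet formula,
\[
\E|D(R)|^2=\sum_kk!\,e_k(R^*R)=\int_0^\infty e^{-u}\det(I+uR^*R)\,du,
\]
where $e_k$ is the $k$th elementary symmetric function of the eigenvalues.

Write $R\in\mathcal K(r)$ if $\|R\|\le r$ and $R$ is within Hilbert--Schmidt distance $1/4$ of a matrix of rank at most $r$. Suppose $R\in\mathcal K(r)$ and $\|E\|_2\le1/4$. For $R+E$ the determinant in the integral is at most $(1+u(r+1)^2)^re^{u/4}$, so $\|D(R+E)\|_{L^2}\le C_r$. Cauchy's estimates for the $L^2$-valued polynomial $s\mapsto D(R+sE)$ then give
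\begin{equation}\label{eq:lip}
\|D(R+E)-D(R)\|_{L^2}\le8C_r\|E\|_2\qquad\text{if }R\in\mathcal K(r),\ \|E\|_2\le\tfrac18 .
\end{equation}

\emph{Inverting a bordered Toeplitz matrix.} We work in slightly greater generality, for use in Theorem~\ref{thm:clock}. Let $\delta\ge N^{-C}$, $0\le L\le C\log N$ and $\lambda=\zeta_0e^{(w-L)/N}$, with $w$ in a fixed compact set. In the present theorem $L=0$. Put
\[
n=N+d,\qquad \mathsf B:=T_n\big((\zeta-\lambda)b\big).
\]
Deleting the first $d$ rows and the last $d$ columns of $\mathsf B$ leaves $T_N(a)-a(\lambda)$.

If a continuous symbol has no zeros and has winding number zero, its Toeplitz sections are eventually invertible with uniformly bounded inverses \cite[Chapter~2]{BS}. Applying this at $\lambda=\zeta_0$ and perturbing gives $\|T_n(b)^{-1}\|\le C$. With $S=T_n(\zeta)$, a comparison of entries shows that
\[
\mathsf B=T_n(b)\,(S-\lambda+ye_1^\top),\qquad y:=T_n(b)^{-1}(b_{-j})_{j=1}^n .
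\]
Since $b/b_-=b_+$ has no negative powers, $\sum_{k\ge0}b_{k-j}h_k=0$ for $j\ge1$. Thus $y_k=-h_k+O(e^{-cn})$.

The matrix $V=(S-\lambda)^{-1}$ has entries $-\lambda^{j-k-1}\mathbf 1_{k\ge j}$. Therefore
\[
1+e_1^\top Vy=1/b_-(\lambda)+o(1),\qquad \|Vy\|\le C,\qquad \|e_1^\top V\|\le C\sqrt Ne^L .
\]
By the Sherman--Morrison formula, $\mathsf B$ is invertible and $\mathsf B^{-1}$ differs from $VT_n(b)^{-1}$ by $O(\sqrt Ne^L)$ in Hilbert--Schmidt norm. Next, $VT_n(b)-b(\lambda)V$ vanishes outside a bounded number of diagonals and a bounded number of final columns, and its entries are $O(e^L)$. We conclude that
\begin{equation}\label{eq:Binv}
\|\mathsf B^{-1}-V/b(\lambda)\|_2\le C\sqrt Ne^L .
\end{equation}

Partition
\[
\mathsf B^{-1}=\begin{pmatrix}P&R\\ \Gamma&U\end{pmatrix},\qquad P\in\C^{N\times d},\quad R\in\C^{N\times N}.
\]
By \eqref{eq:Binv}, there is a scalar $\alpha_N(w)\to\alpha$ such that
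\begin{equation}\label{eq:R}
\big\|R+\alpha_N^{-1}\big(\lambda^{j-k}\mathbf 1_{k\ge j}\big)_{j,k}\big\|_2\le C\sqrt Ne^L .
\end{equation}

Let $i\le d$. Up to an error $O(e^{-cn})$, the $j$th coordinate of $\mathsf B(h_{k-i})_k$ is the coefficient of $\zeta^{i-j}$ in $(\zeta-\lambda)b_+(\zeta)$. This coefficient vanishes for $j>i$ and equals $-\lambda b_+(0)\neq0$ for $j=i$. Since $\|\mathsf B^{-1}\|\le N^C$, it follows that
\[
\Gamma=O(e^{-cN}),\qquad P=W_NC_0+o(1).
\]
Here $W_N$ consists of the first $N$ rows of $W$, and $C_0$ is a fixed invertible $d\times d$ matrix. The identity $J_n\mathsf BJ_n=\mathsf B^\top$ gives $U=J_dP^\top J_N$. Put $\Lambda:=C_0J_dC_0^\top$.

Let $\mathsf B'$ be the lower right $N\times d$ block of $\mathsf B$. Multiplying
$\left(\begin{smallmatrix}M_N-a(\lambda)&\mathsf B'\\0&I_d\end{smallmatrix}\right)$
on the right by $\mathsf B^{-1}$ shows that
\[
Q_N(w):=\frac{(-1)^d}{\det\Lambda}\det\begin{pmatrix}I+\delta XR&XP\\U&\Gamma/\delta\end{pmatrix}
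=\frac{\det(M_N-a(\lambda))}{c_N(w)},
\]
where $c_N=\pm\delta^d\det\Lambda\det\mathsf B$. The block determinant is a polynomial in its lower right block. With $\Gamma_\theta=\Gamma/\delta+e^{i\theta}I_d$, the mean value property and a Schur complement give
\begin{equation}\label{eq:mean}
Q_N(w)=\frac{(-1)^d}{\det\Lambda}\int_0^{2\pi}\det\Gamma_\theta\;D\big(\delta R-P\Gamma_\theta^{-1}U\big)\frac{d\theta}{2\pi}.
\end{equation}
Here $\Gamma/\delta\to0$, and $P\Gamma_\theta^{-1}U=e^{-i\theta}W_N\Lambda W_N^\top J_N+o(1)$ in Hilbert--Schmidt norm.

\emph{Reduction to a finite block.} Call columns $p_1,\dots,p_K$ and rows $q_1,\dots,q_K$ of length $N$ \emph{admissible} if each family is asymptotically orthonormal, all their coordinates tend to zero uniformly, and, in case $\E\xi^2\neq0$, also $p_l^\top p_m\to0$ and $q_lq_m^\top\to0$. Let $\Pi$ consist of $W_N$ followed by the columns $p_m$. Let $\Pi'$ consist of $W_N^\top J_N$ followed by the rows $q_m$. Then
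\begin{equation}\label{eq:block}
\Pi'X\Pi\dto\mathcal G_{d+K}.
\end{equation}
Indeed, the corner $W_N^\top J_NXW_N$ converges to $\Xi$. Up to an arbitrarily small error in $L^2$, it depends on a bounded number of entries of $X$. Every other entry of $\Pi'X\Pi$ is a linear form in $X$ with uniformly small coefficients, so those finitely many entries may be removed from it. The covariance matrix of these forms tends to the identity. Their pseudocovariances are $\E\xi^2$ times a bilinear product of two rows of $\Pi'$ times a bilinear product of two columns of $\Pi$, and they tend to zero. Lindeberg's theorem proves \eqref{eq:block}.

Let $\mathcal D_N(A)$ be \eqref{eq:calD} with $\Pi'X\Pi$ in place of $\mathcal G_{d+K}$. Since $D(\Pi A'\Pi')=\det(I+\Pi'X\Pi A')$, extracting the top coefficient in $e^{-i\theta}$ gives
\begin{equation}\label{eq:mean2}
\mathcal D_N(A)=\frac{(-1)^d}{\det\Lambda}\int_0^{2\pi}e^{id\theta}D\big(\Pi\diag(-e^{-i\theta}\Lambda,A)\Pi'\big)\frac{d\theta}{2\pi}.
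\end{equation}
Suppose that $\|A\|\le r$ and that $A$ is within Hilbert--Schmidt distance $1/5$ of a matrix of rank at most $r$. For large $N$, the argument of $D$ in \eqref{eq:mean2} lies in $\mathcal K(r')$, with $r'$ independent of $K$. Comparing \eqref{eq:mean} and \eqref{eq:mean2} by means of \eqref{eq:lip}, we obtain
\begin{equation}\label{eq:approx}
\|Q_N(w)-\mathcal D_N(A)\|_{L^2}\le C\Big\|\delta R-\sum_{l,m}p_lA_{lm}q_m\Big\|_2+o(1),
\end{equation}
provided the norm on the right is at most $1/10$. In the same way, \eqref{eq:lip}, \eqref{eq:block} and Fatou's lemma give
\begin{equation}\label{eq:liplimit}
\|\mathcal D(A')-\mathcal D(A)\|_{L^2}\le C\|A'-A\|_2\qquad\text{if }\|A'-A\|_2\le\tfrac1{10}.
\end{equation}
The constants do not depend on $K$.

\emph{Passage to the limit.} Take $L=0$ and
\[
p_m(j)=N^{-1/2}\zeta_0^j\varphi_m(j/N),\qquad q_m(k)=-\frac{\bar\alpha}{|\alpha|}N^{-1/2}\zeta_0^{-k}\varphi_m(k/N).
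\]
These are admissible. When $\zeta_0^2\ne1$, the bilinear products tend to zero by summation by parts.

As $w$ ranges over a compact set, the operators $\mathcal V_w$ form a compact set in Hilbert--Schmidt norm. Hence $\mathcal V_w^{[K]}\to\mathcal V_w$ uniformly there, and a single $r$ serves for all the matrices $\beta\mathcal V_w^{[K]}$. Padding $A$ with zeros does not change $\mathcal D(A)$. So \eqref{eq:liplimit} shows that $Q_\beta^{[K]}(w)$ is Cauchy in $L^2$, locally uniformly in $w$. Cauchy's integral formula turns this into $L^2$ convergence of the supremum over any disc. This defines the entire function $Q_\beta$.

By \eqref{eq:R} and Riemann sums, for $A=\beta\mathcal V_w^{[K]}$ the norm on the right of \eqref{eq:approx} converges to $\beta\|\mathcal V_w-\mathcal V_w^{[K]}\|_2$, locally uniformly in $w$. Another use of Cauchy's formula gives
\[
\lim_{K\to\infty}\limsup_{N\to\infty}\ \E\sup_{|w|\le C}\big|Q_N(w)-\mathcal D_N(\beta\mathcal V_w^{[K]})\big|^2=0 .
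\]
For fixed $K$, the function $\mathcal D_N(\beta\mathcal V_w^{[K]})$ converges in law to $Q_\beta^{[K]}$ by \eqref{eq:block}. Therefore $Q_N\dto Q_\beta$.

For real $w\to+\infty$ we have $\|\mathcal V_w\|_2^2\le1/(2w)$. Applying \eqref{eq:liplimit} with $A=0$ shows that $Q_\beta(w)\to\det\Xi$ in $L^2$. The top $d\times d$ block of $W$ is invertible. Thus, given the other entries of $X_\infty$, $\det\Xi$ is a nonzero multiaffine polynomial in the $d^2$ corner entries. These have no atoms, so $\det\Xi\neq0$ almost surely. Hence $Q_\beta\not\equiv0$ almost surely.

The zeros of $Q_N$ therefore converge in law. The last claim follows because $N(a(\zeta_0e^{w/N})-a(\zeta_0))/\alpha\to w$ locally uniformly.
\end{proof}

\subsection{Clock statistics for weaker noise}\label{sec:clock}

When $N\delta\to0$, let $L=L_N$ be the larger solution of
\[
\frac{e^L}{2L}=\frac{|\alpha|}{N\delta}.
\]
For $\delta=N^{-\gamma}$ with $\gamma>1$, this is $L=(\gamma-1)\log N+\log\log N+O(1)$. Define
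\[
\chi:=-\det\mathcal G_{d+1}/\det\Xi .
\]
The last row of $\mathcal G_{d+1}$ is Gaussian and independent of the others. Thus $\chi$ is almost surely nonzero and has a rotation invariant law. When $d=0$ it is a standard complex Gaussian.

\begin{theorem}[Clock statistics]\label{thm:clock}
Let Assumption~\ref{ass:weak} hold. Suppose that $N\delta\to0$ and $\delta\ge N^{-C}$ for some $C$. Then
\[
\mathcal Z_N\big(a(\zeta_0e^{-L/N}),\alpha/N\big)\dto\log\chi+2\pi i\mathbb Z .
\]
\end{theorem}

\begin{proof}
We have $L\to\infty$ and $L=O(\log N)$, so the preceding construction applies. After multiplication by $\delta$, the error in \eqref{eq:R} is $O(L/\sqrt N)$. For large $N$ we have $|\lambda|\le1$, so removing the indicator in \eqref{eq:R} changes $\delta R$ by $O(N\delta)$ in Hilbert--Schmidt norm. What remains is the rank-one matrix with entries
\[
-\frac{\delta}{\alpha_N}\,\zeta_0^{-N}e^{L-w}\,\lambda^j\lambda^{N-k}.
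\]
Set
\[
p(j)=\sqrt{2L/N}\,\zeta_0^je^{-Lj/N},\qquad q(k)=-\frac{\bar\alpha}{|\alpha|}\sqrt{2L/N}\,\zeta_0^{-k}e^{-L(N-k)/N}.
\]
This pair is admissible. Since $L\to\infty$, multiplying $p(j)$ by $e^{wj/N}$, or $q(k)$ by $e^{w(N-k)/N}$, changes these vectors by $o(1)$ in norm. The definition of $L$ now gives $\|\delta R-e^{-w}pq\|_2\to0$, locally uniformly in $w$.

By \eqref{eq:block} and \eqref{eq:approx} with $K=1$, followed by Cauchy's formula,
\[
Q_N(w)\dto\mathcal D(e^{-w})=\det\Xi+e^{-w}\det\mathcal G_{d+1}
\]
locally uniformly. The zeros of the limit are the solutions of $e^w=\chi$. We change variables as in the previous proof.
\end{proof}

\subsection{Ginibre statistics and delocalization for stronger noise}

Let $\mathcal A\subset\T$ be a compact set of simple points, and let $0<\kappa<1$. Define the band
\[
\mathcal B_N=\mathcal B_N(\mathcal A,\kappa):=\Big\{a(\zeta)+\frac{xN\delta^2}{2\,\overline{\alpha(\zeta)}}:\ \zeta\in\mathcal A,\ x\in\mathbb R,\ |x|\le1-\kappa\Big\}.
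\]
The displacement from $a(\zeta)$ is normal to the curve. Write $\langle j\rangle:=\min(j,N+1-j)$.

\begin{theorem}[Ginibre statistics and delocalization]\label{thm:ginibre}
The following statements hold.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item Let $\xi$ be a standard complex Gaussian, $N\delta\to\infty$ and $N\delta^2\to0$. For every deterministic sequence $z_N\in\mathcal B_N$,
\[
\mathcal Z_N(z_N,\sqrt2\,\delta)\dto\Gin .
\]
\item The same convergence holds for $\delta=N^{-\gamma}$, $1/2<\gamma<1$, under Assumption~\ref{ass:strong}.
\item In the setting of \textup{(ii)} there is $c>0$ such that, simultaneously for all $j$ and all unit eigenvectors $v$ with eigenvalue in $\mathcal B_N$,
\[
|v_j|^2\prec N^{-1}+N^{2\gamma-2}e^{-c\langle j\rangle}.
\]
\item If in addition $\xi$ is a standard complex Gaussian, then for every deterministic $I\subset\{1,\dots,N\}$, simultaneously for these eigenvectors,
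\[
\sum_{j\in I}|v_j|^2-\frac{|I|}N\prec N^{\gamma-1}.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Let $z\in\mathcal B_N$ correspond to $(\zeta,x)$, with $\zeta=e^{i\theta_0}$. Put
\[
Y:=(T_N(a)-z)/\delta,\qquad \ell:=N\delta/(2|\alpha|),
\]
so that $M_N-z=\delta(Y+X)$. We check the hypotheses of Proposition~\ref{prop:gauss}. By passing to subsequences, we may assume that $\zeta$ and $x$ converge.

The matrix $Y$ differs by rank at most $2q$ from the circulant $Y^\circ$ with eigenvalues
\[
y=(a(e^{i\theta})-z)/\delta,\qquad \theta\in\tfrac{2\pi}N\mathbb Z,\quad -\pi<\theta-\theta_0\le\pi .
\]
The variable $s=|\alpha|(\theta-\theta_0)/(\delta\ell)$ runs through a lattice of spacing $\pi/\ell^2$. For bounded $s$ we have $y=\ell(\alpha/|\alpha|)(is-x+o(1))$. Since $\zeta$ is simple,
\begin{equation}\label{eq:ylower}
|y|\ge\ell(c|s|-C)\qquad\text{for all }s .
\end{equation}
Riemann sums therefore give, for each fixed $\upsilon>0$,
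\begin{equation}\label{eq:trH}
\tr H_{\upsilon\ell^2}\to\frac1\pi\int_{\mathbb R}\frac{ds}{s^2+x^2+\upsilon}=\frac1{\sqrt{x^2+\upsilon}} .
\end{equation}
This holds for $Y^\circ$, and then for $Y$ by the rank bound.

The solution $\eta$ of $\tr H_{\eta^2}=1$ thus satisfies $\eta^2\sim(1-x^2)\ell^2$. In particular $\eta\asymp N\delta$. Using $\pi^{-1}\int(1+s^2)^{-2}ds=1/2$, we find that $Y^\circ$ is regular in the sense of Appendix~\ref{app:gauss}, with
\[
\fa=\fb=\frac{1-x^2}2,\qquad |\fc|=\frac{|x|\sqrt{1-x^2}}2,\qquad \varrho=\fb+\frac{|\fc|^2}{\fa}=\frac12 .
\]
Regularity is preserved by perturbations of bounded rank, as shown there. Proposition~\ref{prop:gauss} now proves (i).

For (iv), let $\Theta$ be the coordinate projection onto $I$. The matrix $H_{\eta^2}$ differs from its circulant counterpart by a matrix of bounded rank and norm at most $\eta^{-2}$. That counterpart has constant diagonal. Hence $\tr\Theta H_{\eta^2}=|I|/N+O(\eta^{-2})$.

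The set $\mathcal B_N/\delta$ has area $O(N)$. We integrate the last assertion of Proposition~\ref{prop:gauss} over this set; its constant is uniform because the preceding argument applies to every sequence $z\in\mathcal B_N$. The expected number of eigenvectors with eigenvalue in $\mathcal B_N$ for which
\[
\big|v^*\Theta v-|I|/N\big|>C(1+s)/(N\delta)
\]
is then at most $CNe^{-s}$. Taking $s=\log^2N$ proves (iv).

Part (ii) follows from (i) and Proposition~\ref{prop:compare}.

For (iii), apply Proposition~\ref{prop:entries} with $\eps=1/\eta$ at all points of a net in $\mathcal B_N$ of mesh $N^{-3}$. An eigenvector $v$ with eigenvalue in $\mathcal B_N$ satisfies $\|(Y+X)v\|\le\eps$ at some point of the net. By the Cauchy--Schwarz inequality,
\[
|v_j|^2\le2\eps^2\big((Y+X)^*(Y+X)+\eps^2\big)^{-1}_{jj}\prec\omega_j/\eta ,
\]
where $\omega_j$ is defined in \eqref{eq:omega}. This is the stated bound.
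\end{proof}

\begin{remark}
Suppose that almost every point of $\T$ is simple. Then Theorem~\ref{thm:ginibre} covers all but an arbitrarily small proportion of the eigenvalues. Indeed, if $\mathcal A$ is a finite union of arcs, $\mathcal B_N$ has area $(1-\kappa+o(1))|\mathcal A|N\delta^2$. The limiting intensity is $1/(2\pi\delta^2)$. Averaging over discs of radius $\delta$ and using Fatou's lemma shows that $\mathcal B_N$ contains on average at least $(1-\kappa-o(1))N|\mathcal A|/(2\pi)$ eigenvalues.

For Gaussian noise, the three theorems apply to general sequences $\delta_N$, so a diagonal argument shows that the critical processes connect the other two regimes. As $\beta\to0$, with $L\to\infty$ given by $e^L/(2L)=1/\beta$, we have $\mathcal Z(Q_\beta)+L\dto\log\chi+2\pi i\mathbb Z$. As $\beta\to\infty$, for fixed $x\in(-1,1)$,
\[
\frac{\mathcal Z(Q_\beta)-x\beta^2/2}{\sqrt2\,\beta}\dto\Gin .
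\]
\end{remark}

\begin{remark}\label{rem:earlier}
The concentration of the spectrum on $a(\T)$ was studied by Davies and Hager \cite{DH} for Jordan blocks, and by Basak, Paquette, and Zeitouni \cite{BPZ} and Sj\"ostrand and Vogel \cite{SV} for banded symbols. See \cite{Noel} for a recent extension to rough twisted symbols. Basak and Zeitouni \cite{BZ} found the limiting process of the outliers, which stay at macroscopic distance from the curve. Nonnenmacher and Vogel \cite{NV} obtained local statistics for one-dimensional semiclassical operators whose eigenvalues fill a planar region.

The closest work is that of Basak, Vogel, and Zeitouni \cite{BVZ}. For $\gamma>1$ they place most eigenvalues at distance of order $(\log N)/N$ from the curve, and they localize the eigenvectors on sets of size of order $N/\log N$. They leave $\gamma\le1$ open. Theorem~\ref{thm:clock} refines the eigenvalue location to a point process limit. Theorem~\ref{thm:ginibre}(iv) shows, for Gaussian noise, that localization on an interval of length $o(N)$ fails for every $\gamma\in(1/2,1)$, so that $\gamma=1$ is the threshold. To our knowledge, the point process along the curve had not been identified for any $\gamma>1/2$.

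We do not treat non-simple points or the edges $x=\pm1$ of the band. For $\gamma<1$ we do not treat real noise.
\end{remark}

\begin{remark}\label{rem:methods}
Theorems~\ref{thm:critical} and~\ref{thm:clock} use the idea of Vianna's work on matrix ratios \cite{V}. One normalizes the determinant, uses orthogonality of minors to discard a Hilbert--Schmidt tail, and applies a central limit theorem to the remaining rotated block. Here the Volterra operator takes the place of the random hard edge. Expansions in minors also appear in \cite{BZ,BCG}, and bordering is the Grushin method of \cite{SV,BVZ}.

Appendix~\ref{app:gauss} follows the method of Maltsev and Osman \cite{MO}. We need a version independent of the dimension. The criterion for small Gaussian components in \cite[Theorem~1.2]{O} requires a normalized two-resolvent trace to be bounded, and here that trace has order $1/(N\delta^2)$. Appendix~\ref{app:compare} uses random characteristics \cite{SW}, a comparison argument by induction on scales \cite{KY}, and Girko's formula as in \cite{TV15}. Related local laws for Hermitian matrices with small noise are proved in \cite{CEH}.
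\end{remark}

\appendix

\section{A dimension-free criterion for Gaussian noise}\label{app:gauss}

Call a sequence of deterministic square matrices $Y$ \emph{regular} if there are numbers $\eta\to\infty$ such that, at $u=\eta^2$,
\[
\tr H=1,\qquad \eta^2\tr H^2\to\fa>0,\qquad \eta^2\tr H\widetilde H\to\fb>0,\qquad \eta\tr H^2Y\to\fc .
\]
The dimension $n$ of $Y$ is unrestricted. Put $\varrho:=\fb+|\fc|^2/\fa$.

\begin{proposition}\label{prop:gauss}
Let $Y$ be regular and let $G$ be Ginibre. The correlation functions of $\spec(Y+G)$ converge locally uniformly to those of $\varrho^{-1/2}\Gin$. In particular, the point processes converge in law.

Moreover, let $\Theta$ be Hermitian with $\|\Theta\|\le1$. The eigenvalues whose unit eigenvector satisfies $|v^*\Theta v-\tr\Theta H|>s/\eta$ have intensity at most $Ce^{-s}$ at the origin.
\end{proposition}

\begin{proof}
Write $\bG=\bG(\eta)$ and
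\[
\Phi(Y):=\max_{u>0}\big\{\log\det(Y^*Y+u)-u\big\}.
\]
The expression in braces is concave, and the maximum is attained at $u=\eta^2$. Below, $c_m$ denotes positive constants depending only on $m$.

\emph{Stability.} We have $\|\bG\|_2^2=2\tr H=2$. Up to constant factors, the three quantities defining $\fa,\fb,\fc$ are traces of products of two blocks of $\bG$. They are therefore stable under changes of $\bG$ that are $o(1)$ in Hilbert--Schmidt norm.

A bounded scalar shift of $Y$ changes $\bG$ by $O(1/\eta)$ in that norm, by the resolvent identity. A perturbation of bounded rank changes $\bG$ by a matrix of bounded rank and norm at most $2/\eta$. By the Schur complement formula, so does compression of $Y$ to a subspace of bounded codimension, if the new resolvent is extended by zero. In these last two cases $\tr H=\Im\tr\bG/(2\eta)$ changes by $O(\eta^{-2})$.

For $u\asymp\eta^2$ we have $-\partial_u\tr H_u=\tr H_u^2\asymp\eta^{-2}$. The solution of $\tr H_u=1$ therefore moves by $O(\eta)$ under a shift, and by $O(1)$ in the other two cases. All three operations thus preserve regularity and the limits $\fa,\fb,\fc$. The estimates below are uniform over bounded shifts and over compressions of bounded codimension, since they apply to every sequence of such choices.

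For a unit vector $v$, let $Y_v$ be the compression of $Y$ to $v^\perp$. Let $\bG[v]$ be the $2\times2$ matrix of the quadratic forms of the four blocks of $\bG$ at $v$. Jacobi's identity for complementary minors, together with the $O(1)$ bound on the movement of the maximizer, gives
\begin{equation}\label{eq:jacobi}
e^{\Phi(Y_v)-\Phi(Y)}=(1+o(1))\,|\det\bG[v]|,\qquad \eta^2|\det\bG[v]|\le1 .
\end{equation}

\emph{Two exact formulas.} Let $dv$ be the unitarily invariant measure on projective space with mass $\pi^{n-1}/(n-1)!$. The partial Schur decomposition \cite[Section~4]{MO} says that the intensity of triples consisting of an eigenvalue $z$, its eigenvector $v$, and the remaining spectrum is
\begin{equation}\label{eq:schur}
\pi^{-n}e^{-\|(Y-z)v\|^2}\,dv\,d^2z\ \times\ \E\big[|\det(Y_v+G'-z)|^2\,;\ \spec(Y_v+G')\in\cdot\,\big].
\end{equation}
Here $G'$ is Ginibre of size $n-1$.

Let $K(Y)$ be the mass of $\pi^{-n}e^{-\|Yv\|^2}dv$, and let $\nu_Y$ be the corresponding probability measure. Starting from $Y^{(0)}=Y$, draw $v_i$ from $\nu_{Y^{(i-1)}-z_i}$ and put $Y^{(i)}=(Y^{(i-1)})_{v_i}$. Iterating \eqref{eq:schur} gives the $m$-point function
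\begin{equation}\label{eq:rho}
\rho_m(z)=|\Delta(z)|^2\,\E\Big[F(Y^{(m)})\prod_{i=1}^mK(Y^{(i-1)}-z_i)\Big],
\end{equation}
where $\Delta$ is the Vandermonde determinant and $F(Y):=\E\prod_{i=1}^m|\det(Y+G-z_i)|^2$.

With $Z=\diag(z_1,\dots,z_m)$, the duality formula for Ginibre determinants \cite{Gr,MO} is
\begin{equation}\label{eq:dual}
F(Y)=\pi^{-m^2}\int_{\C^{m\times m}}e^{-\tr QQ^*}\det\begin{pmatrix}Q&Y-Z\\-(Y-Z)^*&Q^*\end{pmatrix}dQ .
\end{equation}
The matrices $Q$ and $Z$ act on the first factor of $\C^m\otimes\C^n$, and $Y$ acts on the second.

\emph{The integral over the sphere.} Let $\phi$ be a circular complex Gaussian vector with covariance $H$, and let $p$ be the density of $\|\phi\|^2$. Polar coordinates show that $K(Y)=\pi^{-1}e^{-\Phi(Y)}p(1)$, and that $\nu_Y$ is the law of $\phi$ given $\|\phi\|^2=1$.

The variable $\eta(\|\phi\|^2-1)$ is a centered sum of independent exponential variables with weights at most $1/\eta$. Its variance tends to $\fa$, so its characteristic function tends to $e^{-\fa t^2/2}$. By concavity of the logarithm, that function has modulus at most $(1+t^2/\eta^2)^{-\fa\eta^2/4}$ for large $\eta$. Fourier inversion and dominated convergence give $p(1)\sim\eta/\sqrt{2\pi\fa}$ and $\sup p\le C\eta$. Thus
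\begin{equation}\label{eq:K}
K(Y)=(c_1+o(1))\,(\eta^2/\fa)^{1/2}e^{-\Phi(Y)} .
\end{equation}

Tilt the law of $\phi$ by $e^{t\phi^*\Theta\phi}$, with $t=\pm\eta$. The new covariance $(H^{-1}-t\Theta)^{-1}$ lies between $H/2$ and $2H$. So the new density $p_t$ of $\|\phi\|^2$ is also at most $C\eta$. Consequently,
\begin{equation}\label{eq:conc}
\int e^{t(v^*\Theta v-\tr\Theta H)}\,d\nu_Y=\frac{p_t(1)}{p(1)}\,\E e^{t(\phi^*\Theta\phi-\tr\Theta H)}\le Ce^{Ct^2\tr H^2}\le C .
\end{equation}
Apply this to the Hermitian and anti-Hermitian parts of the blocks of $\eta\bG$. In $\nu_Y$-probability,
\begin{equation}\label{eq:Gv}
\eta\,\bG[v]\to\begin{pmatrix}i\fb&\fc\\ \bar\fc&i\fa\end{pmatrix},\qquad \eta^2|\det\bG[v]|\to\fa\varrho .
\end{equation}
A bounded shift of $Y$, with the accompanying change of $\eta$, changes $\eta\bG$ by $o(1)$ in operator norm. Hence \eqref{eq:Gv} also holds when $v$ is drawn from $\nu_{Y-z}$ with $z$ bounded.

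\emph{The integral over $Q$.} Write $Q=U_1\diag(\sqrt{u_i})U_2^*$ and $u_i=\eta^2+\eta x_i$. Put $Z_k=U_k^*ZU_k$. The determinant in \eqref{eq:dual} equals $\det(\mathsf M+E)$, where
\[
\mathsf M=\bigoplus_{i=1}^m\begin{pmatrix}\sqrt{u_i}&Y\\-Y^*&\sqrt{u_i}\end{pmatrix},\qquad E=\begin{pmatrix}0&-Z_1\\Z_2^*&0\end{pmatrix}.
\]
Define
\[
\psi(u)=\log\det(Y^*Y+u)-u-\Phi(Y),\qquad \tau(u)=\tr H_uY^*,\qquad \sigma=\tr(HY^*)^2 .
\]
Then $|\sigma|\le1$. With $\tau_0=\tau(\eta^2)$ and $x$ bounded,
\[
\psi(\eta^2+\eta x)=-\fa x^2/2+o(1),\qquad \tau(\eta^2+\eta x)=\tau_0-\bar\fc x+o(1).
\]
For bounded $x_i$ we have $\|\mathsf M^{-1}\|=O(1/\eta)$ and $\|\mathsf M^{-1}\|_2=O(1)$. Only the first two terms in the series for $\log\det(I+\mathsf M^{-1}E)$ contribute. They give
\begin{align*}
\log\det(I+\mathsf M^{-1}E)={}&-\sum_i\Big(\tau(u_i)(Z_1)_{ii}+\overline{\tau(u_i)(Z_2)_{ii}}\Big)\\
&-\Re(\sigma\tr Z^2)+\fb\tr Z_1Z_2^*+o(1).
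\end{align*}
Set $\mathsf X=(QQ^*-\eta^2)/\eta$, $\mathsf U=U_1U_2^*$ and $Z'=\mathsf UZ^*\mathsf U^*$. Divided by $\exp(m\Phi(Y)-2\Re(\tau_0\tr Z))$, the integrand in \eqref{eq:dual} becomes
\begin{equation}\label{eq:saddle}
\exp\Big(-\frac\fa2\tr\mathsf X^2+\tr\mathsf X(\bar\fc Z+\fc Z')+\fb\tr ZZ'-\Re(\sigma\tr Z^2)+o(1)\Big).
\end{equation}

We need an integrable bound for this ratio. Let $\hat u_i=\max(u_i,c_0\eta^2)$, with $c_0>0$ small, and put
\[
\mathsf A=\mathsf M^*\mathsf M+\bigoplus_i(\hat u_i-u_i)I=\bigoplus_i\diag(YY^*+\hat u_i,\ Y^*Y+\hat u_i).
\]
Monotonicity and concavity of $\log\det$ give
\[
|\det(\mathsf M+E)|^2\le\det\mathsf A\,\exp\big(2\Re\tr\mathsf A^{-1}\mathsf M^*E+\tr\mathsf A^{-1}E^*E\big).
\]
The last trace is bounded. The first is the linear term above, with $\hat u_i$ in place of $u_i$. Moreover,
\[
|\tau(\hat u_i)-\tau_0|\le|\hat u_i-\eta^2|\,\|H_{\hat u_i}Y^*\|\tr H\le C|x_i| .
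\]
The ratio is therefore at most $C\prod_i\exp(\psi(\hat u_i)+\hat u_i-u_i+C|x_i|)$.

For $u\le2\eta^2$ we have $\psi''(u)\le-c\eta^{-2}$. By concavity, $\psi(\eta^2+\eta x)\le-c\min(x^2,\eta|x|)$. If $c_0$ is small enough, $\psi(\hat u_i)+\hat u_i-u_i$ obeys the same bound with a smaller $c$. For large $\eta$, the ratio is thus at most $C\prod_ie^{-|x_i|}$.

In polar coordinates $dQ=c_m\eta^{m^2}d\mathsf X\,d\mathsf U$, with $d\mathsf U$ the Haar measure. We may now integrate \eqref{eq:saddle} over Hermitian $\mathsf X$. This produces the factor
\[
c_m\fa^{-m^2/2}\exp\Big(\frac{\Re(\bar\fc^2\tr Z^2)+|\fc|^2\tr ZZ'}{\fa}\Big).
\]
Maximizing the case $m=1$ of \eqref{eq:saddle} over $\mathsf X$ gives, on the other hand,
\[
\Phi(Y-z)=\Phi(Y)+\Re\big(-2\tau_0z-\sigma z^2+\bar\fc^2z^2/\fa\big)+\varrho|z|^2+o(1).
\]
Together these yield
\begin{equation}\label{eq:F}
F(Y)=c_m\Big(\frac{\eta^2}\fa\Big)^{m^2/2}\prod_{i=1}^me^{\Phi(Y-z_i)-\varrho|z_i|^2}\Big(\int e^{\varrho\tr ZZ'}d\mathsf U+o(1)\Big).
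\end{equation}

\emph{Conclusion.} Insert \eqref{eq:K}, and \eqref{eq:F} for $Y^{(m)}$, into \eqref{eq:rho}. The remaining exponentials are
\[
\prod_{1\le i\le l\le m}\exp\big(\Phi(Y^{(l)}-z_i)-\Phi(Y^{(l-1)}-z_i)\big).
\]
By \eqref{eq:jacobi} and \eqref{eq:Gv}, each of these $m(m+1)/2$ factors, multiplied by $\eta^2$, is bounded and converges in probability to $\fa\varrho$. The powers of $\eta^2/\fa$ cancel. The Harish-Chandra--Itzykson--Zuber formula states that
\[
|\Delta(z)|^2\int e^{\varrho\tr ZZ'}d\mathsf U=c_m\varrho^{-m(m-1)/2}\det\big[e^{\varrho z_i\bar z_j}\big].
\]
Hence
\[
\rho_m(z)\to c_m\varrho^m\det\big[e^{\varrho(z_i\bar z_j-|z_i|^2/2-|z_j|^2/2)}\big].
\]
The sequence $Y=0$ is regular with $\varrho=1$, so the known Ginibre limit identifies $c_m=\pi^{-m}$. Ginibre counts in bounded sets have exponential moments, so convergence in law follows.

Finally, take $m=1$ and $z_1=0$. Equations \eqref{eq:jacobi}, \eqref{eq:K} and \eqref{eq:F} give $K(Y)F(Y_v)\le C$ for every $v$. The assertion about eigenvectors follows from \eqref{eq:schur} and \eqref{eq:conc}.
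\end{proof}

\section{Resolvent bounds and comparison for non-Gaussian noise}\label{app:compare}

Throughout this appendix, $\delta=N^{-\gamma}$ with $1/2<\gamma<1$, and Assumption~\ref{ass:strong} holds. For $z\in\mathcal B_N$, let $Y$ and $\eta\asymp N^{1-\gamma}$ be as in the proof of Theorem~\ref{thm:ginibre}.

A \emph{hybrid} is a matrix with independent entries, each distributed either as $\xi$ or as a standard complex Gaussian. We write $\bG^0$ for the resolvent \eqref{eq:herm} of $Y$, and $\bG$ for that of $Y$ plus a hybrid. To the $j$th coordinate of each of the two blocks we assign the weight
\begin{equation}\label{eq:omega}
\omega_j:=\delta+\frac{e^{-c\langle j\rangle}}{N\delta},
\end{equation}
where $c>0$ is small.

Let $p=3$ if $\gamma>2/3$, and $p=4$ otherwise. The moments of $\xi$ of order less than $p$ are Gaussian. For some $c_*>0$ and all large $N$,
\begin{equation}\label{eq:sumomega}
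\sum_j\omega_j^{p/2}\le C\big(N\delta^{p/2}+(N\delta)^{-p/2}\big)\le N^{-c_*}.
\end{equation}
In particular, $\max_j\omega_j\le N^{-c_*/2}$. We fix $\theta=c_*/20$.

\begin{proposition}\label{prop:entries}
Uniformly over hybrids, $z\in\mathcal B_N$ and $\eps\ge1/\eta$, we have $\Im\bG_{xx}(\eps)\prec\omega_x$.
\end{proposition}

\begin{proof}
For $\eps\ge N$ the claim is trivial, so assume $\eps\le N$.

\emph{The deterministic matrix.} We first show that
\begin{equation}\label{eq:G0}
\Im\bG^0_{xx}(\eps)\le C\omega_x\qquad(\eps\ge\eta).
\end{equation}
Since $J_NYJ_N=Y^\top$, it suffices to treat the lower block. Put $\eps_0=\delta\eps\ge cN\delta^2$. We may assume $\eps_0\le1$, since otherwise $1/\eps\le\delta$.

Let $\zeta_0$ be the point of $\mathcal A$ associated with $z$, and let $Y_0=T_N(a)-a(\zeta_0)$. Extend $v\in\C^N$ by zero to $\mathbb Z$. The Laurent operator with symbol $a-a(\zeta_0)$ maps $v$ to $Y_0v+f$. Here $\|f\|\le C\|v\|$, and $f$ is supported within distance $q$ of the two ends.

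The function $(\zeta-\zeta_0)/(a(\zeta)-a(\zeta_0))$ has exponentially decaying Fourier coefficients. Hence
\[
|v_{k+1}-\zeta_0v_k|\le g_k+Ce^{-c\langle k\rangle}\|v\|,\qquad \|g\|\le C\|Y_0v\| .
\]
Sum this inequality from $j$ towards the middle of the interval, and average over endpoints at distance at most $\lceil1/\eps_0\rceil=o(N)$. The Cauchy--Schwarz inequality gives
\[
|v_j|^2\le C\big(\eps_0^{-1}\|Y_0v\|^2+\eps_0\|v\|^2+e^{-c\langle j\rangle}\|v\|^2\big).
\]
Since $|z-a(\zeta_0)|\le C\eps_0$, we may replace $Y_0$ by $\delta Y$. Now \eqref{eq:G0} follows from
\[
(Y^*Y+\eps^2)^{-1}_{jj}=\sup_{v\ne0}\frac{|v_j|^2}{\|Yv\|^2+\eps^2\|v\|^2}.
\]

\emph{Gaussian noise.} We claim that, for Ginibre noise and every deterministic $\Theta\ge0$,
\begin{equation}\label{eq:flow}
\tr\Theta\Im\bG(\eps)\prec\tr\Theta\Im\bG^0(\eps+\eta)\qquad(1/\eta\le\eps\le N).
\end{equation}
By monotonicity, it suffices to prove this for $\eps\ge\eps_*:=N^\vartheta/\eta$, with $\vartheta>0$ arbitrarily small.

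Realize the noise as a matrix Brownian motion $B_t$ at time $1$. Let $\bG_t$ be the resolvent for $Y+B_t$, and let $m_t(\eps)=\frac12\Im\tr\bG_t(\eps)$. Along a characteristic $\dot\eps_t=-m_t(\eps_t)$, the drift in It\^o's formula cancels:
\[
d\bG_t=-\bG_t\begin{pmatrix}0&dB_t\\dB_t^*&0\end{pmatrix}\bG_t .
\]
So $f_t=\tr\Theta\Im\bG_t(\eps_t)$ is a nonnegative local martingale. Its quadratic variation has rate at most $C\|\bG_t\Theta\bG_t\|_2^2\le Cf_t^2/\eps_t^2$. This applies in particular to $m_t(\eps_t)$.

By \eqref{eq:trH}, there are $c,C_1>0$ such that
\begin{itemize}
\item $m_0(\eta/2)\ge(1+c)\eta/2$;
\item $m_0(\eps)\ge c\eta$ for $\eta/2\le\eps\le C_1\eta$;
\item $m_0(\eps)\le\eps/4$ for $\eps\ge C_1\eta$.
\end{itemize}
Start a characteristic at $\eps_0\ge\eta/2$. Stop it at time $1$, or when it reaches $\eps_*/2$, or when $m_t(\eps_t)$ has changed by a factor of $2$. If $\eps_0\le C_1\eta$, then $\int\eps_t^{-2}dt\le C/(\eta\eps_*)=CN^{-\vartheta}$. Otherwise $\eps_t\ge\eps_0/2$, and the integral is at most $C\eta^{-2}$.

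The exponential martingale inequality, applied to the logarithms, now shows that $f_t$ and $m_t(\eps_t)$ change only by factors $1+o(1)$, with overwhelming probability. This holds simultaneously for $\eps_0$ in a grid of mesh $N^{-10}$ in $[\eta/2,N^3]$ that contains $\eta/2$. In particular, the characteristic from $\eta/2$ reaches $\eps_*/2$ before time $1$.

Given $\eps\in[\eps_*,N]$, follow the characteristic ending at $\eps_1=\eps$ backwards. Characteristics do not cross, so $\eps_0>\eta/2$. Also $\eps_0\le\eps+N/\eps\le N^2$. Let $\eps'_t$ start at the next grid point above $\eps_0$. Because $\eps m_t(\eps)$ increases with $\eps$, the product $(\eps_t'-\eps_t)\eps_t$ is nonincreasing in $t$. Hence $\eps\le\eps_1'\le2\eps$. The two cases above also show that $\eps_0'\asymp\eps+\eta$. Monotonicity of the resolvent now gives \eqref{eq:flow}. Together with \eqref{eq:G0}, this proves the proposition for Gaussian noise.

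\emph{Hybrids.} We lower $\eps$ by factors $N^\theta$, starting from $N$. Suppose that the claim holds for all hybrids at all scales above $N^\theta\eps$. By monotonicity, $\Im\bG_{xx}(\eps')\prec N^\theta\omega_x$ for all $\eps'\ge\eps$. The spectral theorem gives
\[
|\bG_{xy}|^2\le|\bG|_{xx}|\bG|_{yy},\qquad |\bG(\eps)|\le C\sum_{l\ge0}\Im\bG(2^l\eps).
\]
The terms with $2^l\eps>N$ sum to $O(1/N)$. Therefore
\begin{equation}\label{eq:offdiag}
\bG_{xy}(\eps)\prec N^\theta\sqrt{\omega_x\omega_y}.
\end{equation}
By the resolvent expansion, \eqref{eq:offdiag} remains true uniformly as one entry of the noise varies over the disc of radius $N^\theta$.

Let $f=\Im\bG_{xx}(\eps)/\omega_x$. Its derivatives of order $r$ in the real and imaginary parts of the entry $(i,j)$ are $\prec N^{(r+1)\theta}(\omega_i\omega_j)^{r/2}$. In particular, with overwhelming probability $f$ varies by at most $1$ over that disc.

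Fix an integer $P$, and replace a Gaussian entry $(i,j)$ by a copy of $\xi$. Expand $(1+f)^P$ to order $p$ around the value $0$ of this entry. The terms of order less than $p$ have the same expectation for the two laws. With overwhelming probability, the derivatives of order $p$ are at most $C_PN^{9\theta}(\omega_i\omega_j)^{p/2}(1+f)^P$. The exceptional events are negligible, because all derivatives are polynomially bounded and $\xi$ has all moments. So the replacement multiplies $\E(1+f)^P$ by at most
\[
1+C_PN^{9\theta}(\omega_i\omega_j)^{p/2}.
\]
By \eqref{eq:sumomega}, the product of these factors over $(i,j)$ is bounded. The Gaussian case therefore gives $\E(1+f)^P\le N^{o(1)}$ for every hybrid and every $P$. This means $f\prec1$ and completes the induction.
\end{proof}

\begin{proposition}\label{prop:compare}
For real $f\in C_c^\infty(\C)$, let $\mathcal N(X)=\sum_{w\in\spec(Y+X)}f(w)$. If $G$ is Ginibre, then
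\[
\E e^{i\mathcal N(X)}-\E e^{i\mathcal N(G)}\to0
\]
uniformly in $z\in\mathcal B_N$.
\end{proposition}

\begin{proof}
Since $\delta=o(N\delta^2)$, the points $z+\delta w$ with $w\in\operatorname{supp}f$ lie in a band with slightly larger $\mathcal A$ and smaller $\kappa$. Proposition~\ref{prop:entries} thus applies to $Y-w$, and by a net argument it applies to all these $w$ simultaneously. Put $\eps=N^{-\theta}/\eta$. As in the preceding proof, \eqref{eq:offdiag} holds at this scale for all hybrids.

For a hybrid $X$, let $A_w=Y+X-w$ and define
\[
\mathcal N_\eps(X)=\frac1{4\pi}\int\Delta f(w)\log\det(A_w^*A_w+\eps^2)\,d^2w,\qquad \Psi_w(X)=\eps^2\tr(A_wA_w^*+\eps^2)^{-1}.
\]
Here $\Delta$ is the Laplacian, and $\mathcal N_0=\mathcal N$.

The derivatives of order $r$ of $\mathcal N_\eps$ in the entry $(i,j)$ are $\prec N^{r\theta}(\omega_i\omega_j)^{r/2}$, by \eqref{eq:offdiag}. The same is true for $\Psi_w=\frac\eps2\Im\tr\bG$, because $\eps|(\bG^2)_{xy}|\le(\Im\bG_{xx}\Im\bG_{yy})^{1/2}$. Replacing the entries one at a time and using \eqref{eq:sumomega}, we obtain
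\begin{equation}\label{eq:lindeberg}
\big|\E e^{i\mathcal N_\eps(X)}-\E e^{i\mathcal N_\eps(G)}\big|+\big|\E\Psi_w(X)-\E\Psi_w(G)\big|\le N^{-c_*}.
\end{equation}
It remains to remove the regularization.

We first bound $\E\Psi_w(G)$. Let $e$ be a deterministic unit vector. Condition on the rows of $A_w$ in the directions orthogonal to $e$, and choose a unit vector $\nu$ in their kernel. A Schur complement gives
\[
e^*(A_wA_w^*+\eps^2)^{-1}e\le\big(\eps^2+|e^*A_w\nu|^2\big)^{-1}.
\]
The variable $e^*A_w\nu$ is conditionally a complex Gaussian of variance one. So the right side has expectation at most $C\log N$.

Let $K=\lceil N^\theta\eta^2\rceil$, and let $\Theta$ project onto the left singular vectors of $Y-w$ other than those of the $K$ smallest singular values. The range of $I-\Theta$ contributes at most $CK\eps^2\log N=O(N^{-\theta}\log N)$ to $\E\Psi_w(G)$.

By \eqref{eq:ylower} and interlacing, the $k$th smallest singular value of $Y-w$ is at least $ck/\eta$ for $k>K$. Using monotonicity and then \eqref{eq:flow} at scale $1/\eta$, we get
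\[
\eps^2\tr\Theta(A_wA_w^*+\eps^2)^{-1}\prec\sum_{k>K}\frac{\eta^2}{k^2}\le CN^{-\theta}.
\]
With \eqref{eq:lindeberg}, this shows that $\E\Psi_w\le N^{-\theta/2}$ for both kinds of noise.

Let $s_k$ be the singular values of $A_w$, and put $D_w=\sum_k\log(1+\eps^2/s_k^2)$. Then
\[
|\mathcal N_\eps-\mathcal N|\le C\int_{\operatorname{supp}f}D_w\,d^2w .
\]
On the event $\min_ks_k\ge N^{-B}$ we have $D_w\le C_B(\log N)\Psi_w$, whose expectation tends to zero.

For the complementary event we use \cite[Theorem~2.1]{TV08}. It states that, for i.i.d.\ noise of finite nonzero variance, a deterministic shift of polynomially bounded norm, and any $A>0$, there is $B$ such that the smallest singular value is below $N^{-B}$ with probability $O(N^{-A})$. Also
\[
D_w=\log\det(A_w^*A_w+\eps^2)-2\sum_{w'\in\spec(Y+X)}\log|w'-w| .
\]
Local square integrability of the logarithm gives $\E\int_{\operatorname{supp}f}D_w^2\,d^2w\le N^C$. Choosing $A$ large and applying the Cauchy--Schwarz inequality shows that the complementary event contributes $o(1)$.

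Hence $\E|\mathcal N_\eps-\mathcal N|\to0$ for both $X$ and $G$. The proposition follows from \eqref{eq:lindeberg}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BPZ} A.~Basak, E.~Paquette, and O.~Zeitouni. Spectrum of random perturbations of Toeplitz matrices with finite symbols. \emph{Trans. Amer. Math. Soc.} 373 (2020).
\bibitem{BVZ} A.~Basak, M.~Vogel, and O.~Zeitouni. Localization of eigenvectors of non-Hermitian banded noisy Toeplitz matrices. \emph{Probab. Math. Phys.} 4 (2023).
\bibitem{BZ} A.~Basak and O.~Zeitouni. Outliers of random perturbations of Toeplitz matrices with finite symbols. \emph{Probab. Theory Related Fields} 178 (2020).
\bibitem{BCG} C.~Bordenave, D.~Chafa\"i, and D.~Garc\'ia-Zelada. Convergence of the spectral radius of a random matrix through its characteristic polynomial. \emph{Probab. Theory Related Fields} 182 (2022).
\bibitem{BS} A.~B\"ottcher and B.~Silbermann. \emph{Introduction to Large Truncated Toeplitz Matrices}. Springer, 1999.
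\bibitem{CEH} G.~Cipolloni, L.~Erd\H{o}s, and J.~Henheik. On a Rosenzweig--Porter-type model. arXiv:2607.02446.
\bibitem{DH} E.~B. Davies and M.~Hager. Perturbations of Jordan matrices. \emph{J. Approx. Theory} 156 (2009).
\bibitem{Gr} J.~Grela. Diffusion method in random matrix theory. \emph{J. Phys. A} 49 (2016).
\bibitem{KY} A.~Knowles and J.~Yin. Anisotropic local laws for random matrices. \emph{Probab. Theory Related Fields} 169 (2017).
\bibitem{MO} A.~Maltsev and M.~Osman. Bulk universality for complex non-Hermitian matrices with independent and identically distributed entries. \emph{Probab. Theory Related Fields}; arXiv:2310.11429.
\bibitem{Noel} L.~No\"el. Probabilistic Weyl law for twisted Toeplitz matrices with rough symbols. arXiv:2604.07370.
\bibitem{NV} S.~Nonnenmacher and M.~Vogel. Local eigenvalue statistics of one-dimensional random nonselfadjoint pseudodifferential operators. \emph{J. Eur. Math. Soc.} 23 (2021).
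\bibitem{O} M.~Osman. Bulk universality for sparse complex non-Hermitian random matrices. arXiv:2508.03631.
\bibitem{SV} J.~Sj\"ostrand and M.~Vogel. Toeplitz band matrices with small random perturbations. \emph{Indag. Math.} 32 (2021).
\bibitem{SW} P.~von Soosten and S.~Warzel. Non-ergodic delocalization in the Rosenzweig--Porter model. \emph{Lett. Math. Phys.} 109 (2019).
\bibitem{TV08} T.~Tao and V.~Vu. Random matrices: the circular law. \emph{Commun. Contemp. Math.} 10 (2008).
\bibitem{TV15} T.~Tao and V.~Vu. Random matrices: universality of local spectral statistics of non-Hermitian matrices. \emph{Ann. Probab.} 43 (2015).
\bibitem{V} G.~Vianna. Hard-edge determinant fields and second-moment universality for random matrix ratios. arXiv preprint, August 2026.
\end{thebibliography}

\end{document}
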